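\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\C}{\operatorname{C}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\sr}{\operatorname{sr}}
\newcommand{\hocolim}{\operatorname*{hocolim}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}

\title{Centrality and Stability of Higher Nonstable $K$-Groups}
\author{Claude}
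\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In this paper we extend the normality of the elementary subgroup and the centrality of $K_2$ to all degrees of nonstable algebraic $K$-theory, without a stable range condition. If $n$ is large compared with $i$, then for every commutative or quasifinite ring $R$ the Steinberg group acts trivially on Volodin's group $K_{i,n}(R)$, and this group is isomorphic to $\pi_iB\GL_n(R)^+$. We also prove a local-global principle for these groups over arbitrary rings. As an application, the $K$-groups and the homology of $\GL_n(A[x_1,\dots,x_d])$, where $A$ is commutative Noetherian of finite dimension, stabilize in a range independent of $d$. In particular $H_i(\SL_n(\Z[x_1,\dots,x_d]))\cong H_i(\SL_n(\Z))$ for all $d$ as soon as $n$ is large compared with $i$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
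In 1964, H. Bass \cite{bass} classified the E-normal subgroups $H$ of $\GL_n(R)$, that is, those normalized by the elementary subgroup $\E_n(R)$. They are the subgroups satisfying
\[\E_n(R,J)\subseteq H\subseteq \C_n(R,J)\tag{1.1}\]
for an ideal $J$, where the outer terms are the relative elementary subgroup and the full congruence subgroup. Bass needed $n$ to be large compared with the stable rank $\sr(R)$. Much of the later structure theory grew out of the discovery that for rings close to commutative ones a fixed bound on $n$ suffices. For (1.1) this is due to J. S. Wilson \cite{wilson}, I. Z. Golubchik \cite{golubchik} and L. N. Vaserstein \cite{vaserstein}. A. Bak and R. Preusser \cite{bak-preusser} obtained the corresponding classification for odd dimensional unitary groups over quasifinite rings, a family which contains the general linear groups. See \cite{danilevich} for a recent continuation.

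One implication in each of these classifications is the standard commutator formula, which says that the elementary subgroup acts trivially on the layer between the two bounds (see \cite[Theorem 39]{bak-preusser}). These layers are essentially relative $K_1$-groups, and the formula is the first of a sequence of statements. Namely, the Steinberg group $\St_n(R)$ acts on each of the nonstable groups $K_{i,n}(R)$ of I. A. Volodin \cite{volodin}, and one can ask whether
\[\St_n(R)\text{ acts trivially on }K_{i,n}(R).\tag{1.2}\]
For $i=1$ this says that $\E_n(R)$ is normal in $\GL_n(R)$. In 1977, A. A. Suslin \cite{suslin77} proved it for commutative $R$ and $n\geq3$; for quasifinite rings see \cite{bak}. For $i=2$ it says that $K_{2,n}(R)$ is central in $\St_n(R)$. In the same year W. van der Kallen \cite{kallen77} proved this for commutative $R$ and $n\geq4$. His theorem was extended to almost commutative rings and to Chevalley groups in \cite{voronetsky,lsv}.

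Polynomial rings have a parallel history. Suslin \cite{suslin77} for $i=1$ and M. S. Tulenbaev \cite{tulenbaev} for $i=2$ proved analogs of Quillen's local-global principle \cite{quillen76}. They deduced that $K_{i,n}(A[x_1,\dots,x_d])$ stabilizes in a range independent of $d$, although the stable rank is in general unbounded as $d$ grows.

Work in degrees one and two continues, see for instance \cite{bhaumik,voronetsky26}. In degrees $i\geq3$, the results of this kind known to us for general commutative rings are those of Suslin \cite{suslin82} and van der Kallen \cite{kallen80}, and they require $n$ to be large compared with $\sr(R)$. Concerning homology, K. P. Knudson \cite{knudson} proved $H_*(\SL_n(k[x]))\cong H_*(\SL_n(k))$ for one variable over an infinite field, while M. Wendt \cite{wendt} showed that homotopy invariance fails for groups of rank two over domains which are not fields.

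In this paper we remove the stable range condition in every degree. For each $i$ there is a number $N(i)$ such that (1.2) holds and
\[K_{i,n}(R)\cong\pi_iB\GL_n(R)^+\tag{1.3}\]
for all $n\geq N(i)$ and all quasifinite rings $R$ (Theorems \ref{central} and \ref{plus}). Further, for all $i,\delta$ there is a number $N(i,\delta)$ such that
\[K_{i,n}(P)\cong K_i(P)\quad\text{and}\quad H_i(\GL_n(P))\cong H_i(\GL(P))\tag{1.4}\]
whenever $n\geq N(i,\delta)$ and $P$ is a polynomial ring in any number of variables over a commutative Noetherian ring $A$ of dimension at most $\delta$ (Theorem \ref{polynomial}). If $A$ is regular, it follows that
\[H_i(\GL_n(A[x_1,\dots,x_d]))\cong H_i(\GL_n(A))\quad\text{for all }d.\tag{1.5}\]
Both results rest on a local-global principle for $K_{i,n}$ which holds over arbitrary rings (Theorem \ref{lg}).

The main new tool is the Elimination Theorem \ref{elimination}. It says that for certain nonunital rings, leaving out a bounded number of root subgroups does not change the homotopy type of the Volodin space in a large range. For fundamental groups, elimination of roots was used by E. Voronetsky \cite{voronetsky}. We borrow several other ideas. Adding and duplicating indices, and covering a Volodin space by fixing columns, come from Suslin \cite{suslin81,suslin82}, and the use of Volodin spaces of nonunital rings comes from Suslin and M. Wodzicki \cite{sw}. The rings in Section \ref{sec5} are a variant of Tulenbaev's. Lemma \ref{vanishing} imitates the homological vanishing for torsion FI-modules \cite{ce}, and Lemma \ref{transfer} adapts an argument of T. Vorst \cite{vorst}.

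Our bounds are computable but very large, and in degrees one and two the classical bounds are much better. We treat only the linear members of the family in \cite{bak-preusser}; the unitary case remains open.

Section \ref{sec2} fixes notation. Section \ref{sec3} introduces Volodin spaces and their basic properties. In Section \ref{sec4} we prove the Elimination Theorem and in Section \ref{sec5} the local-global principle. Section \ref{sec6} contains the proofs of (1.2) and (1.3), and the last section those of (1.4) and (1.5).

\section{Notation}\label{sec2}
Set $[n]:=\{1,\dots,n\}$. Rings are associative with $1$, while a {\it nonunital ring} need not have a $1$. Polynomial variables are central. A ring is {\it quasifinite} if it is a direct limit of rings which are finitely generated as modules over their centers. The identity matrix is $e$, the matrix units are $e^{ab}$ and the standard columns are $e_k$. For a nonunital ring $I$, $\GL_n(I)$ is the kernel of $\GL_n(\Z\oplus I)\to\GL_n(\Z)$. Homology is integral unless coefficients are shown.

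The phrase ``for $n\gg m$'' means ``for all $n\geq N$, where $N$ depends only on $m$'', and similarly for several parameters. {\it The bound never depends on a ring.}

Spaces are simplicial sets, and posets are identified with their nerves. A map is {\it $m$-connected} if, at all base points, it is bijective on $\pi_j$ for $j<m$ and surjective on $\pi_m$. We use three standard facts.
\begin{enumerate}
\item[(H1)] Homotopy colimits preserve $m$-connected maps.
\item[(H2)] Let $Z$ be the union of subspaces $Z_a$ depending monotonically on $a$ in a poset $\cP$. Suppose that for each simplex there is a least $a$ such that $Z_a$ contains it. Then $\hocolim Z_a\simeq Z$. Hence there is a spectral sequence $E^2_{pq}=H_p(\cP;H_q(Z_a))\Rightarrow H_{p+q}(Z)$, and likewise for pairs and local coefficients.
\item[(H3)] Let $D$ be a functor from a poset $\cP$ to spaces whose transition maps are $(m+1)$-connected. Then the map from $D(a)$ to the homotopy fibre of $\hocolim D\to\cP$ over $a$ is $m$-connected.
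\end{enumerate}
To obtain (H3), apply the lemma in the proof of Theorem B of \cite{quillen73} to the $m$-th Postnikov truncation of $D$ and use (H1).

\section{Volodin spaces}\label{sec3}
In this section $I$ denotes a nonunital ring and $n\geq3$.

\subsection{Nonstable $K$-groups}
\begin{Definition}
An {\it order} on a finite set $S$ is an irreflexive transitive subset $\sigma\subseteq S\times S$. Its {\it support} is the set of indices occurring in it. We write $\sigma|S':=\sigma\cap(S'\times S')$ and
\[T^\sigma(I):=\Big\{e+\sum_{(a,b)\in\sigma}r_{ab}e^{ab}\ \Big|\ r_{ab}\in I\Big\}.\]
The $p$-simplices of the {\it Volodin space} $V_n(I)$ are the sequences $(g_0,\dots,g_p)$ in $\GL_n(I)$ such that all $g_a^{-1}g_b$ lie in $T^\sigma(I)$ for a single order $\sigma$ on $[n]$. The base point is $e$. The group $\GL_n(I)$ acts freely from the left, with quotient
\[X_n(I):=\bigcup_\sigma BT^\sigma(I)\subseteq B\GL_n(I).\]
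For a ring $R$ and $i\geq1$ set $K_{i,n}(R):=\pi_{i-1}V_n(R)$.
\end{Definition}

We often omit $I$ from the notation. The group $\pi_1X_n$ is the colimit of the groups $T^\sigma$. This is the Steinberg group $\St_n(I)$, with generators $x_{ab}(r)$ for $a\neq b$, $r\in I$ and relations
\begin{align*}
x_{ab}(r)x_{ab}(r')&=x_{ab}(r+r'),\\
[x_{ab}(r),x_{cd}(r')]&=1&&\text{if }b\neq c,\ a\neq d,\\
[x_{ab}(r),x_{bc}(r')]&=x_{ac}(rr')&&\text{if }a\neq c.
\end{align*}
Hence $K_{1,n}(R)=\GL_n(R)/\E_n(R)$, $K_{2,n}(R)=\ker(\St_n(R)\to\E_n(R))$ and $K_{i,n}(R)=\pi_{i-1}X_n(R)$ for $i\geq3$. The action in (1.2) is left translation for $i=1$, conjugation for $i=2$ and the usual action of $\pi_1X_n$ for $i\geq3$. All these functors commute with filtered colimits of rings.

\begin{Theorem}[A. A. Suslin \cite{suslin81,suslin82}]\label{stability}
For any ring $R$, the map $K_{i,n}(R)\to K_{i,n+1}(R)$ is bijective if $n\geq\sr(R)+i$. The direct limit of these maps is Quillen's group $K_i(R)$.
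\end{Theorem}

Recall that $\sr(R)=1$ if $R$ is semilocal, and $\sr(R)\leq\delta+1$ if $R$ is commutative Noetherian of dimension $\delta$.

\begin{Definition}
For $S\subseteq[n]$ let $V_S\subseteq V_n$ and $X_S\subseteq X_n$ be the spaces formed with matrices and orders on $S$. If $\rho$ is an order with support in $S$, let $X^\rho_S$ be the union of the $BT^\sigma$ over all orders $\sigma\supseteq\rho$ on $S$. Set $X^\rho_n:=X^\rho_{[n]}$, so that $X^\rho_S=X^\rho_n\cap X_S$.

In the universal cover of $X_n$, let $W_S$ be the base component of the preimage of $X_S$, and let $W_S^\rho$ be the part of $W_S$ lying over $X^\rho_S$. The deck group of $W_S\to X_S$ is the image $\Gamma_S$ of $\pi_1X_S$ in $\St_n(I)$.
\end{Definition}

\subsection{Adding and exchanging indices}
\begin{Lemma}\label{index}
Let $S$ contain the support of $\rho$ and let $k\notin S$. Let $\xi$ be $x_{ak}(r)$ or $x_{ka}(r)$, where $a\in S$ and $r\in I$.
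\begin{enumerate}[(1)]
\item In $\pi_1X_n^\rho$, the element $\xi$ centralizes the image of the kernel of $\pi_1X_S^\rho\to\GL_n(I)$.
\item $\xi$ fixes the image of $\pi_jV_S$ in $\pi_jV_n$ for $j\geq1$.
\item $\xi$ fixes the image of $H_j(W_S,W_S^\rho)$ in $H_j(W_{S\cup\{k\}},W^\rho_{S\cup\{k\}})$ for $j\geq0$.
\end{enumerate}
\end{Lemma}
\begin{proof}
We treat $\xi=x_{ak}(r)$; for $x_{ka}(r)$ use rows instead of columns. Adjoining $k$ as a greatest element to an order $\sigma$ on $S$ replaces $T^\sigma$ by $I^S\rtimes T^\sigma$, where $I^S$ is the $k$-th column. Let $\hat X_S^\rho\subseteq X^\rho_{S\cup\{k\}}$ be the union of the spaces $B(I^S\rtimes T^\sigma)$ with $\sigma\supseteq\rho$, and set $\hat X_S:=\hat X_S^\emptyset$. The projection $\hat X^\rho_S\to X^\rho_S$ is a pullback of $B(I^S\rtimes\GL_S(I))\to B\GL_S(I)$. Thus it is a fibration with fibre $B(I^S)$, and the inclusion is a section.

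It follows that $\pi_1\hat X_S^\rho=I^S\rtimes\pi_1X_S^\rho$, where the second factor acts through matrices. This gives (1), and (2) for $j=1$. For $j\geq2$ the projection induces an isomorphism $\pi_j\hat X_S\to\pi_jX_S$ and kills $\xi$, which gives (2).

Let $\hat W$ be the base component of the preimage of $\hat X_S$ in the universal cover of $X_n$. Its deck group is $I^S\rtimes\Gamma_S$, since $I^S\cap\Gamma_S=1$ as one sees on matrices. So the projection lifts to an $I^S$-invariant retraction $\hat W\to W_S$, which is a fibration with contractible fibres. Consequently $I^S$ acts trivially on the homology of $\hat W$ relative to the preimage of $W_S^\rho$. The map in (3) factors through this homology group.
\end{proof}

\begin{Lemma}\label{swap}
Suppose that $I$ has a $1$ and $[n]=J\sqcup\{a,b\}$. Then the inclusion $V_{J\cup\{b\}}\to V_n$ is homotopic, relative to $V_J$, to a map into $V_{J\cup\{a\}}$.
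\end{Lemma}
\begin{proof}
Let $\epsilon$ be one of the matrices $e\pm e^{ab}$, $e\pm e^{ba}$. On $V_{J\cup\{b\}}$ the simplices $(g_0,\dots,g_l,\epsilon g_l,\dots,\epsilon g_p)$ form a homotopy from the inclusion to $g\mapsto\epsilon g$. They are simplices of $V_n$ because we may adjoin $a$ to an order as a least or a greatest element.

Let $Z\subseteq V_n$ be the subspace defined by those orders $\sigma$ in which $a$ and $b$ are incomparable and have the same relations to all other indices. It contains $V_{J\cup\{a\}}$. For such $\sigma$, the matrix $\epsilon$ normalizes $T^\sigma$, and both $\sigma\cup\{(a,b)\}$ and $\sigma\cup\{(b,a)\}$ are orders. Hence $Z\epsilon=Z$, and the simplices $(g_0,\dots,g_l,g_l\epsilon,\dots,g_p\epsilon)$ form a homotopy from the inclusion of $Z$ to $g\mapsto g\epsilon$.

Set $w:=(e+e^{ab})(e-e^{ba})(e+e^{ab})$. Running through the initial subproducts of $w$, we get a homotopy from $g\mapsto g$ to $g\mapsto wg$ on $V_{J\cup\{b\}}$, and a homotopy from $g'\mapsto g'$ to $g'\mapsto g'w$ on $V_{J\cup\{a\}}$. They agree on $V_J$, whose vertices commute with each $\epsilon$. Put $g'=wgw^{-1}$ and follow the first homotopy by the reverse of the second. This joins the inclusion to $g\mapsto wgw^{-1}$. On $V_J$ it is a homotopy followed by its reverse, so it can be made stationary there.
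\end{proof}

\subsection{Small supports}
\begin{Lemma}\label{small}
Let $\sigma$ be an order on $[n]$. Let $\mathcal S$ be a family of subsets of $[n]$ such that every subset with at most $2m$ elements lies in a member of $\mathcal S$. Then the inclusion $\bigcup_{S\in\mathcal S}BT^{\sigma|S}\to BT^\sigma$ is $m$-connected.
\end{Lemma}
\begin{proof}
Choose $h:[n]\to\Z$ strictly increasing for $\sigma$, and list the pairs $(a,b)\in\sigma$ by increasing $h(b)-h(a)$. Keeping only the first $l$ matrix entries in this list defines a quotient $Q$ of $T^\sigma$. Let $Q_S$ be the image of $T^{\sigma|S}$. Set $Z_S:=BQ_S$ and $\partial Z_S:=\bigcup_{S'\subsetneq S}Z_{S'}$, and note that $Z_S\cap Z_{S'}=Z_{S\cap S'}$. We show by induction on $l$ that
\[\partial Z_S\to Z_S\text{ is $j$-connected for every integer }j<|S|/2.\tag{3.1}\]
For $Q=T^\sigma$ this proves the lemma, by attaching the missing $Z_S$ in order of size.

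The case $l=0$ is clear. The next quotient $Q'$ is a central extension of $Q$ by the additive group $I$, placed at some position $(a,b)$. Define $Z'_S$ as above from $Q'$. If $\{a,b\}\not\subseteq S$, then $Z'_S$ projects isomorphically to $Z_S$, so (3.1) persists; the full preimage of $Z_S$ is then $Z_S\times BI$.

If $\{a,b\}\subseteq S$, then $Z'_S\to Z_S$ is a fibration with fibre $BI$. Let $Y$ be the preimage of $\partial Z_S$. Then $Y\to Z'_S$ has the required connectivity. The space $Y$ is obtained from $\partial Z'_S$ by attaching successively the pairs
\[(Z_{S'},\partial Z_{S'})\times(BI,*),\qquad S'=S\setminus\{a,b\},\ S\setminus\{a\},\ S\setminus\{b\}.\]
Up to homotopy, these have relative cells only in dimensions at least $|S'|/2+1\geq|S|/2$. This proves (3.1) for $Q'$.
\end{proof}

\section{The Elimination Theorem}\label{sec4}
For a ring $A$ we define the nonunital ring
\[I(A):=\bigoplus_{\alpha\in\mathbb Q,\ \alpha>0}At^\alpha,\]
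where the $t^\alpha$ are central and $t^\alpha t^\beta=t^{\alpha+\beta}$. Every element of $I(A)$ is a product of two elements of $I(A)$.

In this section $S_0\subseteq[n]$ denotes a set with $s\geq1$ elements and $\rho$ an order with support in $S_0$. A subset of $[n]$ is called {\it admissible} if it contains $S_0$. Our goal is to show that $X_n^\rho(I(A))\to X_n(I(A))$ is highly connected. We first show that the relative homology on a small admissible set dies on any much larger one, and then combine this with Lemma \ref{small}.

\subsection{Functors with a modulus}
\begin{Definition}
Let $h$ be a functor from the poset of admissible sets to abelian groups. An increasing function $\phi:\mathbb N\to\mathbb N$ with $\phi(d)>d$ is a {\it modulus} for $h$ if $h(S)\to h(S')$ is zero whenever $S\subseteq S'$ and $|S'|\geq\phi(|S|)$.
\end{Definition}

A modulus passes to subfunctors and quotients. An extension of two functors with moduli has a composite of these as a modulus.

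\begin{Lemma}\label{vanishing}
Let $I$ be a nonunital ring and $M$ a local coefficient system on $X_n$. Let $Y$ be either $X_n^\rho$ or the base point. Suppose that $\phi$ is a modulus for the functors $g_q(S):=H_q(X_S,Y\cap X_S;M)$, $q\leq m$. Then $H_q(X_n,Y;M)=0$ for $q\leq m$ and $n\gg m,s,\phi$.
\end{Lemma}
\begin{proof}
Let $\cP_d$ be the poset of admissible sets with at most $d$ elements. Set $X(d):=\bigcup_{S\in\cP_d}X_S$ and $Y(d):=Y\cap X(d)$.\\
\underline{step 1}\\
Suppose that $d':=\phi(d)+m\leq n$. We show that $H_p(\cP_d;g_q)\to H_p(\cP_{d'};g_q)$ is zero for $p,q\leq m$. It factors through $H_p(\cP_{d'};g')$, where $g'\subseteq g_q$ is the subfunctor generated by the values on $\cP_d$. This subfunctor vanishes on sets with at least $\phi(d)$ elements. So it has a finite filtration whose quotients are each concentrated at a single set $S$ with $|S|<\phi(d)$.

If such a quotient has value $G$ at $S$, then its $p$-th homology is
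\[\tilde H_{p-1}(\{S'\in\cP_{d'}\mid S'\supsetneq S\};G).\]
The poset here is the face poset of the $(d'-|S|-1)$-skeleton of a simplex. It is $(m-1)$-connected since $d'-|S|-1\geq m$. Hence $H_p(\cP_{d'};g')=0$.\\
\underline{step 2}\\
Set $d_0:=s+2m$ and $d_{r+1}:=\phi(d_r)+m$, and let $n\geq d_{m+1}$. By (H2) there are spectral sequences
\[H_p(\cP_d;g_q)\Rightarrow H_{p+q}(X(d),Y(d);M).\]
By step 1, passing from $d_r$ to $d_{r+1}$ lowers the filtration in total degrees at most $m$. After $m+1$ such passages every class is zero. So $H_q(X(d_0),Y(d_0);M)\to H_q(X_n,Y;M)$ is zero for $q\leq m$.

On the other hand, Lemma \ref{small} shows that $X(d_0)\cap BT^\sigma\to BT^\sigma$ is $m$-connected for every $\sigma$. By (H1) and (H2), so are $X(d_0)\to X_n$ and $Y(d_0)\to Y$. Hence the map above is also surjective.
\end{proof}

\subsection{Acyclicity}
In this subsection $I$ is either a ring with $1$ or of the form $I(A)$. For an order $\sigma$ on $S$, let $\sigma[l]$ be the lexicographic order on $S\times[l]$: thus $(a,\alpha)$ precedes $(b,\beta)$ if $(a,b)\in\sigma$, or if $a=b$ and $\alpha<\beta$. We identify $S$ with $S\times\{l\}$, so that $\sigma\subseteq\sigma[l]$.

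\begin{Lemma}\label{duplicate}
The inclusion $T^\sigma(I)\to T^{\sigma[l]}(I)$ induces zero on $H_q$ for $1\leq q<l$.
\end{Lemma}
\begin{proof}~\\
\underline{case 1} Assume that $I$ has a $1$.\\
We use induction on $|S|$, the empty set being trivial. Let $k$ be maximal for $\sigma$ and set $\sigma':=\sigma|(S\setminus\{k\})$. Then $T^\sigma=N\rtimes T^{\sigma'}$, where the abelian group $N$ is the $k$-th column. Using the columns $(k,1),\dots,(k,l)$ we get a subgroup $N^l\rtimes T^{\sigma'}$ of $T^{\sigma[l]}$. For $\lambda\in\{0,1\}^l$ define a homomorphism
\[\iota_\lambda:T^\sigma\to N^l\rtimes T^{\sigma'},\qquad(v,g)\mapsto(\lambda_1v,\dots,\lambda_lv,g).\]
Let $f_\lambda:H_q(T^\sigma)\to H_q(T^{\sigma[l]})$ be the induced map. We claim that
\[\sum_\lambda(-1)^{\lambda_1+\dots+\lambda_l}f_\lambda=0.\tag{4.1}\]
Indeed, $\iota_\lambda$ is $\iota_{(1,\dots,1)}$ followed by a coordinate projection. The homology of $N^l\rtimes T^{\sigma'}$ is the hyperhomology of $T^{\sigma'}$ with coefficients in $C_*(N)^{\otimes l}$, where $C_*(N)$ is the normalized bar complex. Up to sign, the alternating sum of the coordinate projections projects this complex onto $C_{>0}(N)^{\otimes l}$. The latter vanishes in degrees below $l$, which proves (4.1).

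Conjugation by an elementary matrix at position $((k,\alpha),(k,l))$ adds the $\alpha$-th coordinate of $N^l$ to the last one and fixes $T^{\sigma'}$. Hence the terms of (4.1) with $(\lambda_1,\dots,\lambda_{l-1})\neq0$ cancel in pairs. There remains $f_{(0,\dots,0,1)}=f_0$. The left side is induced by the inclusion. The right side factors through $H_q(T^{\sigma'})\to H_q(T^{\sigma'[l]})$, which is zero by induction.\\
\underline{case 2} Assume that $I=I(A)$.\\
Set $B:=A\oplus I$ and choose $h:S\times[l]\to\Z$ strictly increasing for $\sigma[l]$. For rational $\epsilon>0$, multiplying each entry $(a,b)$ by $t^{\epsilon(h(b)-h(a))}$ is an injective homomorphism $\theta_\epsilon:T^{\sigma[l]}(B)\to T^{\sigma[l]}(I)$. The group $T^\sigma(I)$ is the increasing union of the subgroups $\theta_\epsilon(T^\sigma(B))$ as $\epsilon\to0$. So every homology class of $T^\sigma(I)$ comes from one of them, and case 1 applies.
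\end{proof}

\begin{Proposition}\label{acyclic}
The functor $S\mapsto\tilde H_j(X_S^\rho)$ has a modulus depending only on $j$. Further, $\tilde H_j(X_n)=0$ for $n\gg j$.
\end{Proposition}
\begin{proof}
The spaces are connected, so let $j\geq1$ and $l:=j+1$. Apply (H2) to the cover of $X_S^\rho$ by the $BT^\sigma$ with $\sigma\supseteq\rho$. The indexing poset has the least element $\rho$, whence $E^2_{j0}=0$. The assignment $\sigma\mapsto\sigma[l]$ is monotone, so it gives a map to the spectral sequence for $X^\rho_{S\times[l]}$. By Lemma \ref{duplicate} this map is zero on $E^2_{j-q,q}$ for $1\leq q\leq j$. A composite of $j$ such maps is therefore zero on $H_j$. If $|S'|\geq l^j|S|$, the inclusion $X_S^\rho\to X^\rho_{S'}$ factors through such a composite. This proves the first assertion. The second follows from Lemma \ref{vanishing} with $\rho=\emptyset$, $s=1$ and $Y$ the base point.
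\end{proof}

\subsection{Elimination of roots}
\begin{Theorem}[Elimination Theorem]\label{elimination}
For $n\gg m,s$ and every ring $A$, the inclusion $X_n^\rho(I(A))\to X_n(I(A))$ is $m$-connected.
\end{Theorem}
\begin{proof}
We may assume that $m\geq2$. Set $I:=I(A)$, $\Gamma:=\St_n(I)$ and $h_j(S):=H_j(W_S,W_S^\rho)$.\\
\underline{step 1}\\
We show by induction on $j\geq0$ that $h_j$ has a modulus depending only on $j$. There is a spectral sequence of the covering, natural in $S$,
\[E^2_{pq}=H_p(\Gamma_S;h_q(S))\Rightarrow H_{p+q}(X_S,X_S^\rho).\]
The abutment has such a modulus by Proposition \ref{acyclic}, applied to $\rho$ and to $\emptyset$. The terms with $q<j$ have such moduli by induction. Hence so does $E^2_{0j}$, which is the group of coinvariants of $h_j(S)$.

Thus, once $S'\supseteq S$ is large enough, the image of $h_j(S)$ in $h_j(S')$ consists of sums of elements $\gamma z-z$ with $\gamma\in\Gamma_{S'}$ and $z\in h_j(S')$. Let $k\notin S'$. By Lemma \ref{index}(3), the image of $z$ in $h_j(S'\cup\{k\})$ is fixed by all $x_{ak}(r)$ and $x_{kb}(r')$ with $a,b\in S'$. So it is fixed by their commutators $x_{ab}(rr')$, and these generate $\Gamma_{S'}$. Therefore $h_j(S)\to h_j(S'\cup\{k\})$ is zero.\\
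\underline{step 2}\\
We have $H_j(X_S,X_S^\rho;\Z\Gamma)=\Z\Gamma\otimes_{\Z\Gamma_S}h_j(S)$, and this functor has the same modulus as $h_j$. Let $W$ be the universal cover of $X_n$ and $W^\rho$ the preimage of $X_n^\rho$. Lemma \ref{vanishing} yields
\[H_j(W,W^\rho)=0\quad\text{for }j\leq m.\tag{4.2}\]
In particular $W^\rho$ is connected and $H_1(W^\rho)=0$. So $\Pi:=\pi_1X_n^\rho\to\Gamma$ is surjective with perfect kernel.\\
\underline{step 3}\\
We show that this kernel is central. The group $\Pi$ is generated by the $x_{ab}(r)$ for which $(a,b)$ lies in an order containing $\rho$. For admissible $S\neq[n]$, let $\Pi_S$ be the image of $\pi_1X_S^\rho$ in $\Pi$, and let $Z_S$ be the kernel of $\Pi_S\to\GL_n(I)$. By Lemma \ref{index}(1), $Z_S$ centralizes all $x_{ak}(r)$ and $x_{ka}(r)$ with $a\in S$, $k\notin S$.

These elements generate $\Pi$. Indeed, let $x_{ab}(rr')$ be a generator with $a,b$ both inside or both outside $S$, and choose $c$ on the other side. Some order contains $\rho$, $(a,c)$ and $(c,b)$, so $x_{ab}(rr')=[x_{ac}(r),x_{cb}(r')]$ holds in $\Pi$. Hence the subgroup $Z$ generated by all $Z_S$ is central.

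For arbitrary $a\neq b$ and $r\in I$, choose $k\notin S_0\cup\{a,b\}$ and a factorization $r=r'r''$. Set $y_{ab}(r):=[x_{ak}(r'),x_{kb}(r'')]\in\Pi$. Each Steinberg relation among these elements holds for their matrices, and it involves only elements of some $\Pi_S$ with $|S|\leq s+7$. So for $n>s+7$ it holds modulo $Z$. For the same reason $y_{ab}(r)\equiv x_{ab}(r)$ modulo $Z$ whenever $x_{ab}(r)$ is a generator of $\Pi$. Thus $\Pi\to\Pi/Z$ factors through $\Gamma$, and the kernel of $\Pi\to\Gamma$ lies in $Z$.

Being perfect and abelian, the kernel is trivial. So $W^\rho$ is simply connected, and the theorem follows from (4.2) and the relative Hurewicz theorem.
\end{proof}

\section{The local-global principle}\label{sec5}
\subsection{Excision}
In this subsection $R\to A$ denotes a ring homomorphism and $I:=I(A)$. Then $R\oplus I$ is a ring with ideal $I$, and the projection to $R$ is split.

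\begin{Proposition}\label{excision}
For $n\gg m$ and $0\leq j\leq m$, the natural map
\[\pi_jV_n(I)\to\ker\big(\pi_jV_n(R\oplus I)\to\pi_jV_n(R)\big)\]
is bijective.
\end{Proposition}
\begin{proof}
For a nonunital ring $B$, let $\cV(B)$ be the poset of pairs $(\sigma,gT^\sigma(B))$ with $g\in\GL_n(B)$, ordered by inclusion in both entries. The simplices of $V_n(B)$ with all vertices in a given coset form a contractible space. So (H2) gives a natural equivalence $\cV(B)\simeq V_n(B)$. In the same way, the subposet $\cV^\rho(B)$ defined by $\sigma\supseteq\rho$ corresponds to the preimage of $X_n^\rho(B)$.

Let $f:\cV(R\oplus I)\to\cV(R)$ be the projection. Set $l:=m+2$, and let $\cV'\subseteq\cV(R)$ consist of the pairs whose order has at most $2l$ indices in its support. For $z=(\sigma,gT^\sigma(R))$, the poset $\cV'_{\leq z}$ is equivalent by (H2) to the preimage of $\bigcup_{|S|\leq2l}BT^{\sigma|S}(R)$ in the universal cover of $BT^\sigma(R)$. By Lemma \ref{small} it is $(l-1)$-connected. Hence $\cV'\to\cV(R)$ is $l$-connected.

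Let $\mathcal E$ be the diagonal of the bisimplicial set of pairs of chains
\[x_0\leq\dots\leq x_p\text{ in }\cV',\qquad y_0\leq\dots\leq y_q\text{ in }\cV(R\oplus I),\qquad x_p\leq f(y_0).\]
The two evident maps $\mathcal E\to\cV(R)$ are homotopic, as in the proof of Theorem A of \cite{quillen73}. Since $\mathcal E=\hocolim_y\cV'_{\leq f(y)}$, the map $\mathcal E\to\cV(R\oplus I)$ is $l$-connected.

The space $\mathcal E$ is also the homotopy colimit of the contravariant functor $D(x):=\{y\mid x\leq f(y)\}$ on $\cV'$. If $x=(\rho,gT^\rho(R))$, then
\[(\sigma,hT^\sigma(I))\mapsto(\sigma,ghT^\sigma(R\oplus I))\]
is an isomorphism $\cV^\rho(I)\to D(x)$. Given $x'\leq x$, choose $g$ in the coset of $x'$. Then $D(x)\to D(x')$ becomes an inclusion $\cV^\rho(I)\subseteq\cV^{\rho'}(I)$. Apply Theorem \ref{elimination} to $\rho$ and to $\rho'$ with $s=2l$. It shows that all these inclusions are $l$-connected for $n\gg m$.

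By (H3), $\cV(I)=D((\emptyset,\{e\}))$ maps to the homotopy fibre of $\mathcal E\to\cV'$ by an $(m+1)$-connected map. For $j\leq m$ we obtain exact sequences
\[\pi_{j+1}V_n(R\oplus I)\to\pi_{j+1}V_n(R)\to\pi_jV_n(I)\to\pi_jV_n(R\oplus I)\to\pi_jV_n(R).\]
The first arrow is split surjective, which proves the assertion for $j\geq1$. For $j=0$ injectivity follows as well, because the map is $\GL_n(I)$-equivariant and $\GL_n(I)$ is transitive on $\pi_0V_n(I)$.
\end{proof}

\subsection{Dilation and patching}
In this subsection $R$ denotes an algebra over a commutative ring $C$. For a maximal ideal $\m$ of $C$ set $R_\m:=(C\setminus\m)^{-1}R$.

\begin{Lemma}\label{colimit}
The ring $R\oplus I(R_\m)$ is a filtered colimit of copies of $R[u]$ along homomorphisms $u\mapsto cu^k$, where $c\in C\setminus\m$ and $k\geq1$. In one of the copies, $u$ represents $t$.
\end{Lemma}
\begin{proof}
Take one copy for each pair $(N,s)\in\mathbb N\times(C\setminus\m)$ and map it to $R\oplus I(R_\m)$ by $u\mapsto t^{1/N}/s$. A morphism $(N,s)\to(kN,s')$ is an element $c\in C\setminus\m$ with $sc=s'^k$, and it acts by $u\mapsto cu^k$. Any two objects map to a third. Two parallel morphisms out of $(N,s)$ are equalized by a further substitution $u\mapsto su$. So the category is filtered.

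The images of the copies exhaust $R\oplus I(R_\m)$. A polynomial with image zero has constant term zero, and its other coefficients are killed by some $c\in C\setminus\m$. So it is killed by $u\mapsto cu$.
\end{proof}

For a functor $\cK$ on rings and $z\in\cK(R[x])$, we write $z(a)$ for the image of $z$ under a central substitution $x\mapsto a$.

\begin{Theorem}[Local-global principle]\label{lg}
Let $n\gg m$. Let $\cK$ be one of the functors $\pi_jV_n$ with $1\leq j\leq m$, or $\pi_j(V_n,V_{n-1})$ with $2\leq j\leq m$. Let $z\in\cK(R[x])$. If $z=z(0)$ in $\cK(R_\m[x])$ for every maximal ideal $\m$ of $C$, then $z=z(0)$ in $\cK(R[x])$.
\end{Theorem}
\begin{proof}~\\
\underline{step 1}\\
For any ring homomorphism $B\to A$, the map
\[\ker\big(\cK(B\oplus I(A))\to\cK(B)\big)\to\ker\big(\cK(A\oplus I(A))\to\cK(A)\big)\tag{5.1}\]
is bijective. For $\pi_jV_n$ this is Proposition \ref{excision}. The long exact sequence of the pair $(V_n,V_{n-1})$ stays exact on passing to kernels of compatibly split projections. So the relative case follows by the five lemma.\\
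\underline{step 2}\\
Let $w\in\cK(R[y])$ satisfy $w(0)=1$ and become trivial over $R_\m[y]$. We show that $w(cy)=1$ for some $c\in C\setminus\m$. Take $B:=R[y]$ and $A:=R_\m[y]$. The element $w(ty)$ lies in the source of (5.1) and has trivial image, so it is trivial. By Lemma \ref{colimit}, applied to $B$, we have $w(cu^ky)=1$ in $\cK(R[y,u])$ for some $c$ and $k$. Now set $u=1$.\\
\underline{step 3}\\
Let $J$ be the set of all $c\in C$ such that $z(x+cy)=z(x)$ in $\cK(R[x,y])$. Substituting for $x$ and $y$ shows that $J$ is an ideal. Apply step 2 to the $C$-algebra $R[x]$ and $w:=z(x+y)z(x)^{-1}$. It shows that $J$ lies in no maximal ideal. Hence $z(x+y)=z(x)$, and we set $x=0$.
\end{proof}

\section{The action of the Steinberg group}\label{sec6}
In this section $R$ denotes a quasifinite ring. For $n\geq3$ the group $\E_n(R)$ is perfect and normal in $\GL_n(R)$ \cite{bak}, and $B\GL_n(R)^+$ denotes the plus construction with respect to it.

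\begin{Theorem}\label{central}
For $n\gg i$, the group $\St_n(R)$ acts trivially on $K_{i,n}(R)$.
\end{Theorem}
\begin{proof}
The case $i=1$ is the normality just recalled, so let $i\geq2$. Passing to a direct limit, we may assume that $R$ is finitely generated as a module over its center $C$. Then each $R_\m$ is semilocal.

Let $z\in K_{i,n}(R)$, $r\in R$ and $a<n$. Let $\xi\in\St_n(R[x])$ be $x_{an}(rx)$ or $x_{na}(rx)$, and set
\[w:=({}^\xi z)z^{-1}\in K_{i,n}(R[x]).\]
By Theorem \ref{stability}, the image of $z$ in $K_{i,n}(R_\m)$ comes from $K_{i,n-1}(R_\m)$. By Lemma \ref{index}(2), $w$ is therefore trivial over $R_\m[x]$. Theorem \ref{lg} gives $w=w(0)=1$. Setting $x=1$, we see that $z$ is fixed by all $x_{an}(r)$ and $x_{na}(r)$. These generate $\St_n(R)$.
\end{proof}

\begin{Theorem}\label{plus}
For $n\gg i$ there is an isomorphism $K_{i,n}(R)\cong\pi_iB\GL_n(R)^+$, natural in $R$ and compatible with stabilization.
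\end{Theorem}
\begin{proof}
For $i=1$ both sides equal $\GL_n(R)/\E_n(R)$. Let $m:=i-1\geq1$, so that the right side is $\pi_{m+1}B\E_n(R)^+$. The homotopy fibre of $X_n\to B\E_n(R)$ is the base component $V^0$ of $V_n$. Consider the Moore--Postnikov tower
\[X_n\to Z_m\to\dots\to Z_0=B\E_n(R),\]
in which $Z_j\to Z_{j-1}$ has fibre $K(\pi_jV_n,j)$ and $X_n\to Z_m$ is $(m+1)$-connected. By Theorem \ref{central} and \cite[Lemma 4.70]{hatcher} these fibrations are principal. That is, $Z_j$ is the homotopy fibre of a map $Z_{j-1}\to K(\pi_jV_n,j+1)$.

This map extends over the simply connected space $Z_{j-1}^+$. Let $Z'_j$ be the homotopy fibre of the extension. Then $Z_j\to Z'_j$ is a homotopy pullback of an acyclic map, so it is acyclic. The group $\pi_1Z'_j$ is abelian and a quotient of the perfect group $\St_n(R)$, so it is trivial. Hence $Z'_j=Z_j^+$. It follows that $Z_m\to Z_0$ and $Z_m^+\to Z_0^+$ have the same homotopy fibre, namely the $m$-th Postnikov truncation of $V^0$.

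By Proposition \ref{acyclic}, $\tilde H_j(X_n)=0$ for $j\leq m+1$. Thus $X_n^+$ and $Z_m^+$ are $(m+1)$-connected. Let $F$ be the homotopy fibre of $X_n^+\to B\E_n(R)^+$. We conclude that both natural maps
\[\pi_mV^0\to\pi_mF\leftarrow\pi_{m+1}B\E_n(R)^+\]
are isomorphisms.
\end{proof}

\section{Polynomial rings}\label{sec7}
In this section all rings are commutative and $A$ denotes a Noetherian ring of dimension at most $\delta$. A {\it polynomial ring} is a ring $A[x_1,\dots,x_d]$ with $d\geq0$. A finite family of columns is {\it unimodular} if it forms a left invertible matrix, or equivalently if it is linearly independent modulo every maximal ideal. Our induction starts from the following known result.

\begin{Theorem}[A. A. Suslin \cite{suslin77}, M. S. Tulenbaev \cite{tulenbaev}]\label{low}
Let $P$ be a polynomial ring and $r\geq\max(5,\delta+3)$. Then $\E_r(P)$ is transitive on unimodular columns, and $K_{i,r}(P)\to K_i(P)$ is bijective for $i=1,2$.
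\end{Theorem}

\begin{Definition}
Let $m\geq1$. A ring $R$ is {\it $m$-stable at $r$} if $\E_r(R)$ is transitive on unimodular columns and the map $V_{r-1}(R)\to V_r(R)$ is $m$-connected and bijective on $\pi_1$.
\end{Definition}

\subsection{Localization}
\begin{Lemma}\label{transfer}
Let $r\gg m$ and suppose that all polynomial rings are $m$-stable at $r$. Then so is $P_\m[x]$, for every polynomial ring $P$ and every maximal ideal $\m$ of $P$.
\end{Lemma}
\begin{proof}
Set $I:=I(P_\m[y])$. By Lemma \ref{colimit}, $P[y]\oplus I$ is a filtered colimit of polynomial rings, so it is $m$-stable at $r$. So is $P[y]$. By Proposition \ref{excision}, the maps $\pi_jV_{r-1}(I)\to\pi_jV_r(I)$ for $j\leq m$ are then surjective or bijective as the definition requires.

Now apply Proposition \ref{excision} to $P_\m\oplus I$ and Theorem \ref{stability} to $P_\m$. This gives the same properties for $P_\m\oplus I$. (For $j=0$ we use that $\pi_0V_r$ of a commutative ring is a group.) They pass to $P_\m[x]$, which is a retract of $P_\m\oplus I$ by the homomorphisms $x\mapsto ty$ and $t^\alpha\mapsto1$, $y\mapsto x$.

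Finally let $v(x)$ be a unimodular column over $P_\m[x]$. As $P_\m$ is local, we may assume that $v(0)=e_1$. Choose a row $w$ with $wv=1$. Replacing it by $w+e_1^{T}(e-vw)$, we may assume that $w(0)=e_1^T$. Then $v(ty)$ and $w(ty)$ have entries in $P[y]\oplus I$. So $v(ty)\in\E_r(P[y]\oplus I)e_1$, and we substitute $t^\alpha\mapsto1$, $y\mapsto x$.
\end{proof}

\subsection{The complex of unimodular families}
\begin{Definition}
The simplicial complex $U_n(R)$ has as vertices the pairs $(k,v)$, where $k\in[n]$ is called the {\it colour} and $v\in R^n$ is unimodular. A finite set of vertices is a simplex if the colours are distinct and the columns form a unimodular family.
\end{Definition}

\begin{Proposition}\label{compare}
Let $m\geq2$ and $n\geq m+5$. For rings $R$ which are $(m-1)$-stable at all $r$ with $n-m-1\leq r\leq n$, there is a natural isomorphism
\[\pi_m(V_n(R),V_{n-1}(R))\cong H_m(U_n(R)).\]
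\end{Proposition}
\begin{proof}
Write $U:=U_n(R)$. For a simplex $u=\{(k,v_k)\mid k\in K\}$, let $V(u)\subseteq V_n$ consist of the simplices all of whose vertices $g$ satisfy $ge_k=v_k$ for $k\in K$. The group $T^\sigma$ fixes $e_k$ if $k$ is minimal for $\sigma$. So the spaces $V(u)$ with $u$ a vertex cover $V_n$, and their nonempty intersections are among the $V(u)$. Let $W$ be the universal cover of the base component of $V_n$, and let $W(u)$ be the preimage of $V(u)$.\\
\underline{step 1}\\
Let $|K|\leq m+2$. By transitivity, $u$ is an $\E_n(R)$-translate of the standard simplex $\{(k,e_k)\mid k\in K\}$. For the standard simplex, deleting the rows and columns in $K$ gives a retraction $V(u)\to V_{[n]\setminus K}$. A sequence of vertices of $V(u)$ is a simplex exactly if its image is one, since $K$ can be placed below all other indices. So the retraction is a homotopy equivalence.

By hypothesis, $W(u)$ is therefore simply connected, and the inclusions $W(u)\subseteq W(u')\subseteq W$ for $\emptyset\neq u'\subseteq u$ are $(m-1)$-connected. Set $\cH(u):=H_m(W,W(u))$. The Hurewicz theorem gives $\cH(\{(n,e_n)\})=\pi_m(V_n,V_{n-1})$.\\
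\underline{step 2}\\
The Mayer--Vietoris double complex $\bigoplus_{\dim u=p}C_q(W(u))$ is a subcomplex of $C_*(U)\otimes C_*(W)$, and it maps to $C_*(W)$ by a quasi-isomorphism. So the homology of the quotient complex is the kernel of $H_*(U\times W)\to H_*(W)$. The spectral sequence of the quotient has
\[E^1_{pq}=\bigoplus_{\dim u=p}H_q(W,W(u)),\]
which vanishes for $q<m$ and $p\leq m+1$ by step 1. The K\"unneth formula now gives $\tilde H_j(U)=0$ for $j<m$ and a natural isomorphism
\[H_m(U)\cong\operatorname{coker}\Big(\bigoplus_{\dim u=1}\cH(u)\to\bigoplus_{\dim u=0}\cH(u)\Big).\tag{7.1}\]
Further, $U$ is simply connected. Indeed, the $W(u)$ are connected for vertices and edges, so every edge loop of $U$ lifts to $\hocolim_uW(u)\simeq W$.\\
\underline{step 3}\\
Let $u'\subseteq u$ be simplices of dimension at most $2$. By the sequence of a triple, $\cH(u)\to\cH(u')$ is surjective and its kernel is the image of $H_m(W(u'),W(u))$.

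If $u$ is an edge with vertices $u_1,u_2$, then $H_m(W(u_1),W(u))\to\cH(u_2)$ is zero. For standard edges this follows from Lemma \ref{swap} and the Hurewicz theorem, and the other edges are translates of these. By symmetry the two surjections $\cH(u)\to\cH(u_1)$ and $\cH(u)\to\cH(u_2)$ have the same kernel. They define an isomorphism $\cH(u_1)\cong\cH(u_2)$.

These isomorphisms are compatible on each triangle, since the group of the triangle surjects onto those of its faces. They form a local system on $U$, which is constant because $U$ is simply connected. So the group of any vertex maps isomorphically to the cokernel in (7.1).
\end{proof}

The next lemma plays the role of Horrocks' theorem. Set $L:=2^{m+2}$ and $c:=(m+2)L$.

\begin{Lemma}\label{horrocks}
Let $n\geq c$ and let $K\subseteq U_n(R)$ be a finite subcomplex of dimension at most $m$. Let $b_1,\dots,b_c\in R^n$ be a unimodular family, and let $f\in R$ lie in only finitely many maximal ideals. Suppose that the columns of each simplex of $K$, together with $b_1,\dots,b_c$, are linearly independent modulo every maximal ideal not containing $f$. Then the inclusion $K\to U_n(R)$ is null-homotopic.
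\end{Lemma}
\begin{proof}
We use the following observation twice. Let $\psi:K'\to U_n(R)$ be a simplicial map. Suppose a vertex $v_u$ of $U_n(R)$ is given for each simplex $u$ of $K'$, such that
\[\psi(u_0)\cup\{v_{u_0},\dots,v_{u_p}\}\text{ is a simplex for every chain }u_0\subsetneq\dots\subsetneq u_p.\tag{7.2}\]
Then $\psi$ is homotopic to the map $u\mapsto v_u$ on the barycentric subdivision. To see this, choose a vertex $\lambda(u)$ of each $u$. The map $\lambda$ is a simplicial approximation of the identity, and the simplices $\{\psi\lambda(u_0),\dots,\psi\lambda(u_l),v_{u_l},\dots,v_{u_p}\}$ form the homotopy.

Divide $[c]$ into blocks $J_0,\dots,J_{m+1}$ of size $L$.\\
\underline{step 1}\\
We choose $v_u$ for the simplices $u$ of $K$ by induction on $p=\dim u$. The vertices of $u$ and the vertices $v_{u'}$ with $u'\subsetneq u$ are fewer than $L$ in number. Give $v_u$ a colour different from theirs. As its column take a linear combination of the $b_j$, $j\in J_p$, with first coefficient $1$, which lies outside the span of their columns modulo each maximal ideal containing $f$. This is possible modulo one maximal ideal, because such combinations span a space of dimension $L$. The Chinese remainder theorem makes it possible for all of them at once.

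We check (7.2). The colours are distinct. Modulo a maximal ideal containing $f$, the columns are independent by construction. Modulo any other maximal ideal they are independent by hypothesis, since the $v_{u_l}$ are nonzero combinations from different blocks. So the inclusion is homotopic to a simplicial map $\psi:K'\to U_n(R)$, with $\dim K'\leq m$, whose columns lie in the span of the $b_j$ with $j\notin J_{m+1}$.\\
\underline{step 2}\\
For each simplex $u$ of $K'$ choose $k\in J_{m+1}$ which is not a colour of $\psi(u)$, and set $v_u:=(k,b_k)$. Then (7.2) holds, since $b_1,\dots,b_c$ is unimodular. The resulting map takes values in the single simplex $\{(k,b_k)\mid k\in J_{m+1}\}$.
\end{proof}

\subsection{Stability}
\begin{Proposition}\label{connected}
For $n\gg m,\delta$, every polynomial ring is $m$-stable at $n$.
\end{Proposition}
\begin{proof}
For $m=1$ this is Theorem \ref{low}. Let $m\geq2$ and assume the assertion for $m-1$. By Lemma \ref{transfer}, for $n\gg m,\delta$ Proposition \ref{compare} applies to all polynomial rings $R$ and all the rings $R_\m[x]$. We also require $n>c+m+\delta$, and that Theorem \ref{lg} applies to $\cK:=\pi_m(V_n,V_{n-1})$. Finally we require $\cK(A)=0$, which holds for $n\gg m,\delta$ by Theorem \ref{stability}.

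Fix such an $n$. We show by induction on $d$ that $\cK(P)=0$ for $P=A[x_1,\dots,x_d]$. Let $d\geq1$ and $z\in\cK(P)$. The corresponding class in $H_m(U_n(P))$ is supported on a finite subcomplex $K$ of dimension at most $m$.\\
\underline{step 1}\\
Let $Y$ be an $(n-c)\times c$ matrix of new variables, and let $b_1,\dots,b_c$ be the columns of $\binom{e}{Y}$. For a simplex $u$ of $K$, let $\mathfrak a_u\subseteq P[Y]$ be the ideal of maximal minors of the matrix formed by the columns of $u$ and $b_1,\dots,b_c$. We claim that every prime containing $\mathfrak a_u$ has height at least $n-c-m$.

It suffices to check this in the geometric fibres over $\operatorname{Spec}P$. Write the columns of $u$ as a block matrix $\binom{u'}{u''}$, where $u'$ has $c$ rows. The minors vanish at $Y$ exactly if $Yu'\eta=u''\eta$ for some $\eta\neq0$. Then $u'\eta\neq0$, as the columns of $u$ are independent. So each $\eta$ imposes $n-c$ independent conditions on $Y$. Since $\eta$ ranges over a projective space of dimension at most $m$, the claim follows.

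Hence every prime containing $\mathfrak a:=\prod_u\mathfrak a_u$ has height greater than $\delta$.\\
\underline{step 2}\\
Over a Noetherian ring, the ideal of leading coefficients of an ideal of polynomials in one variable has height at least that of the ideal itself (Suslin's lemma, see \cite[Chapter III, \S3]{lam}). Set $x:=x_d$, call the other variables of $P[Y]$ $y_1,\dots,y_q$, and order monomials lexicographically with $y_q>\dots>y_1>x$. Repeated application of the lemma gives an $f\in\mathfrak a$ with leading coefficient $1$.

Choose $D>\deg f$. Set $y'_l:=y_l-x^{D^l}$ and $R:=A[y'_1,\dots,y'_q]$. Then $R$ is a polynomial ring, $P[Y]=R[x]$, and $f$ is monic in $x$ over $R$.\\
\underline{step 3}\\
Let $\m$ be a maximal ideal of $R$. The ring $R_\m[x]/(f)$ is finite over $R_\m$, so it has finitely many maximal ideals. By Lemma \ref{horrocks}, the image of $K$ in $U_n(R_\m[x])$ is null-homotopic. By Proposition \ref{compare}, $z$ vanishes in $\cK(R_\m[x])$.

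Theorem \ref{lg} now shows that the image of $z$ in $\cK(R[x])$ equals its value at $x=0$. The composite $P\to R[x]\to R$ kills $x_d$, so it factors through $A[x_1,\dots,x_{d-1}]$. By induction this value is zero. Since $P$ is a retract of $P[Y]=R[x]$, we get $z=0$.
\end{proof}

\begin{Theorem}\label{polynomial}
Let $n\gg i,\delta$. Then for every $d$ and $P=A[x_1,\dots,x_d]$ the maps
\[K_{i,n}(P)\to K_i(P),\qquad H_i(\GL_n(P))\to H_i(\GL(P)),\qquad H_i(\E_n(P))\to H_i(\E(P))\]
are isomorphisms.
\end{Theorem}
\begin{proof}
By Proposition \ref{connected}, the maps $K_{j,r}(P)\to K_{j,r+1}(P)$ are bijective for all $j\leq i+1$ and $r\geq n$. This gives the first assertion. By Theorem \ref{plus}, the maps $B\GL_r(P)^+\to B\GL_{r+1}(P)^+$ are then $(i+1)$-connected. So are the maps of their universal covers $B\E_r(P)^+\to B\E_{r+1}(P)^+$. The plus construction preserves homology, which gives the other two assertions.
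\end{proof}

\begin{Corollary}
Suppose that $A$ is regular and $n\gg i,\delta$. Then for every $d$ the inclusion $A\to A[x_1,\dots,x_d]$ induces isomorphisms on $K_{i,n}$, $H_i(\GL_n)$ and $H_i(\E_n)$. In particular, if $A$ is $\Z$ or a field and $n\gg i$, then
\[H_i(\SL_n(A[x_1,\dots,x_d]))\cong H_i(\SL_n(A))\quad\text{for all }d.\]
\end{Corollary}
\begin{proof}
By \cite[\S6, Theorem 8]{quillen73}, the map $B\GL(A)^+\to B\GL(A[x_1,\dots,x_d])^+$ is a homotopy equivalence. Apply Theorem \ref{polynomial} to both rings. If $A$ is $\Z$ or a field, then $\SL_n=\E_n$ over both rings by \cite{suslin77}.
\end{proof}

\end{document}
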